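# Hydrodynamic limit for complex balanced reaction–diffusion systems: Renormalised solutions and law of large numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study several species of particles that perform random walks on a lattice and react on each site according to the law of mass action. For every complex balanced network, in every dimension and with arbitrary positive diffusivities, we prove that all limit points of the empirical densities are global renormalised solutions of the corresponding reaction–diffusion system. The order of the reactions is unrestricted. The number of particles per site is of order one, and the initial law needs only a macroscopic profile and bounded entropy per site. A law of large numbers follows on the lifespan of any strong solution. The proof uses a nested truncation of non-local copies of the density, related to the simultaneous truncation that Hopf and Tang introduced for interface problems. Here the copies are block averages on a finite hierarchy of scales.

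*Keywords and phrases:* hydrodynamic limit, reaction–diffusion master equation, complex balance, renormalised solutions, non-local truncation.

## 1 Introduction

This article derives the mass-action system

$$
\partial_tu_j-a_j\Delta u_j=f_j(u):=\sum_{r}\kappa_r\,u^{\alpha^r}\nu^r_j\qquad\text{in }(0,\infty)\times\mathbb T^d,\quad j=1,\dots,n, \tag{1.1}
$$

from its standard lattice particle model. Here $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $a_j>0$. The index $r$ runs through finitely many reactions $\alpha^r\to\beta^r$, with $\alpha^r,\beta^r\in\mathbb N_0^n$, $\nu^r=\beta^r-\alpha^r$ and $\kappa_r>0$.

Let $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$. A configuration $\eta:\mathbb T_N\to\mathbb N_0^n$ records the number $\eta_j(x)$ of particles of species $j$ at the site $x$. The Markov chain $(\eta_t)_{t\ge0}$ has two kinds of transitions.

- Each particle of species $j$ jumps to each neighbouring site at rate $a_jN^2$.
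- At each site, $\eta(x)$ changes to $\eta(x)+\nu^r$ at rate $\kappa_r(\eta(x))_{\alpha^r}$, where $(m)_\alpha=\prod_jm_j(m_j-1)\cdots(m_j-\alpha_j+1)$.

We assume that the network is complex balanced. This covers every single reversible reaction

$$
\alpha_1A_1+\dots+\alpha_nA_n\rightleftharpoons\beta_1A_1+\dots+\beta_nA_n
$$

with $\alpha\ne\beta$, and every network with detailed balance. The difficulty is the growth of the rates. Entropy bounds the occupation numbers in $L\log L$, whereas the rates are polynomials of arbitrary degree. There is no uniform bound on the expected number of reactions per site, so one cannot pass to the limit in the weak formulation.

**Renormalised solutions.** The same lack of integrability affects (1.1) itself. Fischer [Fi15] overcame it by writing equations for $\zeta(u)$, where $D\zeta$ has compact support. His construction first yields an equation with a defect measure for a truncation of $u$. The defect becomes small as the truncation is removed, and a weak chain rule then eliminates it. He proved weak–strong uniqueness in [Fi17], using truncations that vary on a logarithmic scale.

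Hopf and Tang [HT26] treated rates that also depend on densities on the other side of an interface. They import these densities by a measure-preserving reflection and let the truncation act on the original and the imported densities together. The set where one is moderate and the other large cannot be handled pointwise, and they control it after integration. Our truncation is also non-local, a similar set arises in our estimates, and we use their localised form of the weak chain rule.

**Objectives and strategy.** For particles, the natural first attempt is to truncate the average of $\eta$ over blocks of side $\ell$. This puts two conflicting demands on $\ell$. A bound on the block average bounds the reaction rates only by a power of $\ell$, so local equilibrium can be established only if $\ell$ is a small power of $N$. On the other hand, the jumps create an Itô correction of size $N^2\ell^{-d-2}$ wherever the truncation is nonlinear. This vanishes only if $\ell\gg N^{2/(d+2)}$.

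We therefore use copies of the density on several scales $\ell_1\ll\dots\ll\ell_J\ll N$. We average on scale $\ell_1$ and truncate, average the result on scale $\ell_2$ and truncate at a lower level, and so on. The innermost truncation controls the reactions. The correction from scale $\ell_k$ survives only where the copy on that scale is large while the next copy is moderate, and this event is rare enough to compensate for the divergent factor. On the last scale the factor is itself small. The outcome is Proposition 3.7, the main estimate of the paper. It gives a limit equation with a small defect measure.

**State of the art.** When the number of particles per site diverges, laws of large numbers go back to Arnold and Theodosopulu [AT80] and Kotelenez [Ko88]. Lower densities are treated for a scalar model by Blount [Bl94]. When an exclusion rule bounds the occupation numbers, the limit was obtained by De Masi, Ferrari and Lebowitz [DFL86].

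The closest results concern unbounded occupation numbers of order one. Boldrighini, De Masi, Pellegrinotti and Presutti [BDPP87] treat one species with polynomial birth and death rates, the death rate dominating. Their method uses correlation functions; see [DP91, Ch04] for this approach and its extensions. Entropy methods were applied by Mourragui [Mo96] and, for two species, by Perrut [Pe00], under growth restrictions on the rates. We know of no result for general reversible networks, and of no derivation of renormalised solutions of (1.1) from a particle system.

Our probabilistic tools are classical. One-block and two-block estimates originate in [GPV88]. The use of the Feynman–Kac formula, including maxima over finite families of test functions, follows [KOV89, KL99]. Nonlinear functions of mesoscopic averages were combined with logarithmic Sobolev inequalities in [FT04], for hyperbolic limits. The new ingredients are the nested truncation and the estimate of its cost.

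**Outline of the paper.** Section 1.1 recalls the entropy structure. Section 2 contains the hypotheses, the truncation and the main results. Section 3 proves the block estimates, and Section 4 passes to the limit.

### 1.1 The entropy structure

The network is *complex balanced* if there is $u^*\in(0,\infty)^n$ such that

$$
\sum_{r:\,\alpha^r=\gamma}\kappa_r(u^*)^{\alpha^r}=\sum_{r:\,\beta^r=\gamma}\kappa_r(u^*)^{\alpha^r}\qquad\text{for all }\gamma\in\mathbb N_0^n. \tag{1.2}
$$

The inequality $p\log(p'/p)\le p'-p$ then gives

$$
\sum_jf_j(u)\log\frac{u_j}{u_j^*}\le\sum_r\kappa_r(u^*)^{\alpha^r}\Big[(u/u^*)^{\beta^r}-(u/u^*)^{\alpha^r}\Big]=0. \tag{1.3}
$$

The particle system is itself a complex balanced network, whose species are the pairs $(j,x)$. Such a chain does not explode [ACKK18], and it has a product Poisson stationary law [ACK10]. We call this law $\pi$. Under $\pi$, the $\eta_j(x)$ are independent Poisson variables with means $u_j^*$.

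Let $\mathcal L=\mathcal L^{\rm diff}+\mathcal L^{\rm react}$ be the generator, and let $q(\eta,\eta')$ be the rates of the particle jumps. These rates are reversible for $\pi$. Set

$$
\mathcal D(\varphi)=\frac12\sum_{\eta,\eta'}\pi(\eta)q(\eta,\eta')\big(\varphi(\eta')-\varphi(\eta)\big)^2 .
$$

Write $\pi[\cdot]$ for the expectation under $\pi$. By stationarity, $-\pi[\varphi\mathcal L\varphi]$ equals the same expression formed with all transition rates. Hence

$$
\pi[\varphi\mathcal L\varphi]\le-\mathcal D(\varphi)\qquad\text{for finitely supported }\varphi. \tag{1.4}
$$

## 2 Main results

### 2.1 Hypotheses and notation

For vectors of densities, $|\cdot|$ is the $\ell^1$-norm. For a field $F$ on $\mathbb T_N$, put $\langle F\rangle=N^{-d}\sum_xF(x)$. Functions on $\mathbb T^d$ are evaluated at $x/N$, and lattice fields are also regarded as step functions on $\mathbb T^d$. For a lattice unit vector $e$, put $\nabla_eF=F(\cdot+e)-F$.

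- **(H1)** The network satisfies (1.2).
- **(H2)** The law $\mu_N$ of $\eta_0$ has relative entropy $H(\mu_N|\pi)\le H_0N^d$.
- **(H3)** There is $u_0:\mathbb T^d\to[0,\infty)^n$ with $|u_0|\log(1+|u_0|)\in L^1$ such that $\langle\phi\,\eta_0\rangle\to\int\phi\,u_0$ in probability for all $\phi\in C(\mathbb T^d)$.

Product Poisson laws with a continuous profile are admissible. So are deterministic configurations that converge weakly and have $\langle|\eta_0|\log(1+|\eta_0|)\rangle$ bounded.

We fix an arbitrary $T<\infty$. For fields depending on time and on the configuration, we write

$$
\mathbb A[F]=\mathbb E\int_0^T\langle F(t,\eta_t)\rangle\,dt,\qquad F\simeq F'\iff\lim_{N\to\infty}\mathbb A\big[|F-F'|\big]=0 .
$$

A local function of $\eta$ is identified with the field of its translates. Constants $C,c>0$ may depend on $T$ and on the data. Unless indicated, they do not depend on $N$, on test functions, or on the parameter $K$ below. We always let $N\to\infty$ first, and $o(1)$ refers to this limit.

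### 2.2 Truncation across scales

Let $m_*=\max(1,\max_r|\alpha^r|)$. Fix $J\in\mathbb N$ with

$$
(5/6)^J(d+4)(m_*+1)\le1,\qquad\text{and put}\qquad\ell_k=\big\lceil N^{(5/6)^{J+1-k}}\big\rceil,\quad k=1,\dots,J. \tag{2.1}
$$

Thus $\ell_{k+1}\sim\ell_k^{6/5}$ and $\ell_J\sim N^{5/6}$. Let $P_k$ be the convolution with the probability kernel $w_k(z)$ proportional to $(1-|z|_\infty/\ell_k)_+^4$. Writing $w=w_k(z)$ and $w'=w_k(z+e)$, we have $w\le C\ell_k^{-d}$ and

$$
|w'-w|^2\le C\ell_k^{-d-2}(w+w'),\qquad w'\le2w+C\ell_k^{-d-4}. \tag{2.2}
$$

Moreover, $w_k\ge c\,\ell_k^{-d-4}$ on its support.

We carry the total density as an extra component. For $u\in\mathbb R^n$, let $\hat u=(\sum_ju_j,u)$. If $u\ge0$, then $\hat u$ lies in the convex cone

$$
\mathcal C=\{y=(y^0,\dots,y^n):0\le y^j\le y^0\}.
$$

Fix a smooth non-increasing $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For a large integer $K\ge5$, define the decreasing levels $E_k=\mathrm e^{2K(J+1-k)}$ for $k=1,\dots,J$, and put $E_0=\infty$. Then

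$$
2\mathrm e^KE_k\le E_{k-1}/64. \tag{2.3}
$$

The truncations are

$$
\theta_k(s)=\int_0^s\chi\Big(\frac1K\log\frac{s'}{E_k}\Big)ds',\qquad\xi_k(y)=\big(\theta_k(y^0),\ \theta_k'(y^0)y^1,\dots,\theta_k'(y^0)y^n\big).
$$

They have the following properties on $\mathcal C$.

- **(T1)** We have $\min(s,E_k)\le\theta_k(s)\le s$ and $s\theta_k'(s)\le\theta_k(s)$. The map $\xi_k:\mathcal C\to\mathcal C$ is the identity for $y^0\le E_k$ and is constant for $y^0\ge\mathrm e^KE_k$.
- **(T2)** We have $|D\xi_k(y)|^2\le C\theta_k'(y^0)$ and $|D^2\xi_k(y)|\le C/(Ky^0)$.
- **(T3)** We have $\xi_J\circ\dots\circ\xi_1=\xi_J$.

The first bound in (T2) uses $|\chi'|^2\le C\chi$. For (T3), let $k<J$. If $y^0>E_k$, then $\xi_J$ takes its constant value at both $y$ and $\xi_k(y)$. Otherwise $\xi_k(y)=y$.

For any $\eta:\mathbb T_N\to[0,\infty)^n$, define recursively

$$
v_0=\hat\eta,\qquad y_k=P_kv_{k-1},\qquad v_k=\xi_k(y_k),\qquad M_k=D\xi_k(y_k)^{\top}.
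$$

We also write $u^N=P_1\eta$, so that $y_1=\hat u^N$, and $\Xi(u)=\xi_J(\hat u)$.

For large $N$, the value $y_k(x)$ depends only on the sites within distance $2\ell_k$ of $x$. By (T1),

$$
y_k^0\le P_k\cdots P_1|\eta|. \tag{2.4}
$$

Let tildes mark the fields built from a second configuration $\tilde\eta$. The maps $\xi_k$ are Lipschitz uniformly in $K$, so

$$
\sum_x|y_k-\tilde y_k|+\ell_k^d\|y_k-\tilde y_k\|_\infty+\ell_k^{d+1}\|\nabla_e(y_k-\tilde y_k)\|_\infty\le C\sum_x|\eta-\tilde\eta|. \tag{2.5}
$$

### 2.3 Solution concept and main results

**Definition 2.1 (Renormalised solutions [Fi15]).** A non-negative $u\in L^\infty_{\rm loc}([0,\infty);L^1(\mathbb T^d))^n$ with $\sqrt{u_j}\in L^2_{\rm loc}([0,\infty);H^1(\mathbb T^d))$ is a *renormalised solution* of (1.1) with initial value $u_0$ if

$$
\int\phi(0)\zeta(u_0)+\iint\Big[\partial_t\phi\,\zeta(u)+\phi\,D\zeta(u)f(u)-\sum_ja_j\nabla u_j\cdot\nabla\big(\phi D_j\zeta(u)\big)\Big]=0 \tag{2.6}
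$$

for all $\phi\in C_c^\infty([0,\infty)\times\mathbb T^d)$ and all $\zeta\in C^\infty([0,\infty)^n)$ with $D\zeta$ compactly supported.

**Theorem 2.2 (Hydrodynamic limit).** *Assume (H1)–(H3). The empirical measures*

$$
N^{-d}\sum_{x\in\mathbb T_N}\eta_t(x)\,dt\otimes\delta_{x/N}
$$

*are tight in the vague topology on $[0,\infty)\times\mathbb T^d$. Every subsequential limit in law almost surely has a density $u$ that is a renormalised solution of (1.1) with initial value $u_0$. Along the same subsequence, $u^N\to u$ in law in $L^1((0,T)\times\mathbb T^d)^n$ for every $T$.*

A *strong solution* on $[0,T^*)$ is a weak solution of (1.1) that is Lipschitz continuous and strictly positive on $[0,T]\times\mathbb T^d$ for every $T<T^*$.

**Theorem 2.3 (Law of large numbers).** *Assume (H1)–(H3), and let $U$ be a strong solution on $[0,T^*)$ with $U(0)=u_0$. Then, for all $T<T^*$ and $\phi\in C(\mathbb T^d)$,*

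$$
\lim_{N\to\infty}\ \sup_{t\le T}\ \mathbb E\Big|\langle\phi\,\eta_t\rangle-\int\phi\,U(t)\Big|=0 .
$$

**Remark 2.4.** Smooth positive data always have a strong solution on a maximal interval $[0,T^*)$, and $T^*<\infty$ only if this solution becomes unbounded. Theorem 2.3 holds on the whole of this interval. For global regularity of quadratic systems, see [So18, FMT20, BDD26]. Beyond $T^*$, Theorem 2.2 still applies, but we do not claim that the limit is unique or deterministic.

## 3 Block estimates and the cost of truncation

### 3.1 Consequences of the entropy bound

Let $\mathbb E_\pi$ refer to the stationary chain. The entropy inequality on path space gives, for integrable path functionals $X_1,\dots,X_m$,

$$
\mathbb E\max_iX_i\le H_0N^d+\log\sum_i\mathbb E_\pi\mathrm e^{X_i}. \tag{3.1}
$$

**Lemma 3.1 (Uniform integrability).** *For probability measures $\lambda_1,\dots,\lambda_m$ on $[0,T]$,*

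$$
\mathbb E\max_i\int\big\langle|\eta_t|\log(1+|\eta_t|)\big\rangle\,\lambda_i(dt)\le C+2N^{-d}\log m. \tag{3.2}
$$

*Moreover,*

$$
\sup_{t\le T}\mathbb E\big\langle|v_J(\eta_t)-P_J\cdots P_1\hat\eta_t|\big\rangle\le C/K. \tag{3.3}
$$

*Proof.* If $Y$ is a Poisson variable, then $(1+Y)^{Y/2}$ is integrable. So (3.2) follows from (3.1), Jensen's inequality in time and stationarity.

The difference in (3.3) equals $\sum_kP_J\cdots P_{k+1}(v_k-y_k)$. By (T1), $|v_k-y_k|\le CK^{-1}y_k^0\log(1+y_k^0)$. Now use (2.4), convexity and (3.2). ∎

For a bounded antisymmetric function $\omega(\eta,\eta')$ on the particle jumps, set

$$
V_\omega(\eta)=N^{-d}\sum_{\eta'}q(\eta,\eta')\,\omega(\eta,\eta'),\qquad W_\omega(\eta)=N^{-d}\sum_{\eta'}q(\eta,\eta')\,\omega(\eta,\eta')^2 .
$$

In the next lemma, all functions may depend piecewise continuously on time.

**Lemma 3.2 (Variational bound).** *Let $F_1,\dots,F_m$ grow at most linearly in the total number of particles. Suppose that $\pi[\varphi^2F_i(t)]\le\mathcal D(\varphi)$ for all $i$, all $t$ and all finitely supported $\varphi$. Then*

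$$
\mathbb E\max_i\int_0^TF_i(t,\eta_t)\,dt\le H_0N^d+\log m. \tag{3.4}
$$

*In particular, for bounded antisymmetric $\omega_1,\dots,\omega_m$,*

$$
\mathbb E\max_i\int_0^T\Big(V_{\omega_i}-\frac K2W_{\omega_i}\Big)dt\le\frac{H_0+N^{-d}\log m}{K}. \tag{3.5}
$$

*Proof.* Kill the chain when the number of particles exceeds $R$. Let $\varphi_s(\eta)$ be the expectation of $\exp\int_s^TF_i\,dt$ on the event of survival, given $\eta_s=\eta$. On the finite set of surviving states, $-\partial_s\varphi_s=(\mathcal L+F_i)\varphi_s$. By (1.4), $\pi[\varphi_s^2]$ is non-decreasing in $s$, so $\pi[\varphi_0]\le1$. Letting $R\to\infty$ gives $\mathbb E_\pi\exp\int_0^TF_i\,dt\le1$. Now (3.1) yields (3.4).

Write $\varphi'=\varphi(\eta')$. Reversibility and Young's inequality give

$$
N^d\pi[\varphi^2V_\omega]=\frac12\sum\pi q\,\omega\,(\varphi-\varphi')(\varphi+\varphi')\le\mathcal D(\varphi)+\frac12N^d\pi[\varphi^2W_\omega].
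$$

Applying this to $K\omega_i$ proves (3.5). ∎

Let $B$ be a lattice cube of radius $L$, with $1\le L<N/2$. Let $\rho_B$ be the mean of $|\eta|$ over $B$. A bar denotes the conditional expectation under $\pi$, given the configuration outside $B$ and the number of particles of each species in $B$. Under this conditional law, the particles in $B$ have independent uniform positions. We use two standard facts.

First, a random walk in $B$ with unit rates satisfies the Poincaré and logarithmic Sobolev inequalities with constant $CL^2$. Both inequalities tensorise [DS96]. Hence

$$
\pi\big[(\varphi-\bar\varphi)^2\big]+\pi\big[\varphi^2\log\big(\varphi^2/\overline{\varphi^2}\big)\big]\le CL^2N^{-2}\,\mathcal D_B(\varphi), \tag{3.6}
$$

where $\mathcal D_B$ is the part of $\mathcal D$ due to jumps inside $B$. Note that $\sum_x\mathcal D_{B+x}\le CL^d\mathcal D$.

Second, call a function $Z$ of $\eta|_B$ *regular* if it changes by at most $CL^{-d}$ when one particle is moved to any other site of $B$. The bounded differences inequality [Mc89] gives, for such $Z$,

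$$
\overline{\mathbf 1\{L^d|Z-\bar Z|^2>s\rho_B\}}\le2\mathrm e^{-2cs}\qquad(s\ge0). \tag{3.7}
$$

**Lemma 3.3 (Fluctuations in a block).** *If $Z$ is regular, then, with the convention $0/0=0$,*

$$
\mathbb A\Big[\Big(\frac{|Z-\bar Z|^2}{\rho_B}-L^{-d}\log^2N\Big)_+\Big]\le CL^2N^{-2}.
$$

*Proof.* Put $Y=(L^d|Z-\bar Z|^2/\rho_B-\log^2N)_+$. By (3.7),

$$
\log\overline{\mathrm e^{cY}}\le2\mathrm e^{-2c\log^2N}\le N^{-2}
$$

for large $N$. The conditional entropy inequality and (3.6) give

$$
c\,\pi[\varphi^2Y]\le CL^2N^{-2}\mathcal D_B(\varphi)+N^{-2}\pi[\varphi^2].
$$

Sum over all translates. We find that (3.4) applies to $F=N^d(c'N^2L^{-d-2}\langle Y\rangle-C)$ for some $c'>0$. Thus $\mathbb A[Y]\le CL^{d+2}N^{-2}$. ∎

### 3.2 Local equilibrium

If $B$ contains the sites on which $y_1(x)$ depends, then independence of the positions gives

$$
\overline{y_1^0(x)}=\rho_B,\qquad\overline{\big|y_1(x)-\overline{y_1(x)}\big|^2}\le C\rho_B\,\ell_1^{-d}. \tag{3.8}
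$$

The vector $\overline{y_1(x)}$ is the same for all such $x$.

**Lemma 3.4 (Two-block estimate).** *Uniformly in $z$,*

$$
\mathbb A\big[|y_1(\cdot+z)-y_1|\big]\le C|z|_\infty/N+o(1). \tag{3.9}
$$

*Consequently $v_J\simeq\Xi(u^N)$, and for $\phi\in C([0,T]\times\mathbb T^d)^{n+1}$,*

$$
P_1M_1P_2M_2\cdots P_JM_J\phi\ \simeq\ M_1P_2M_2\cdots P_JM_J\phi\ \simeq\ D\xi_J(y_1)^\top\phi. \tag{3.10}
$$

*Proof.* By the triangle inequality, we may assume $L:=|z|_\infty+\ell_1\le N/10$. The function

$$
Z=L^{-d}\sum_{|x|_\infty\le L}|y_1(x+z)-y_1(x)|
$$

is regular on the cube $B$ of radius $4L$. By (3.8), $\bar Z\le C(\rho_B\ell_1^{-d})^{1/2}$. Since $\mathbb A[\rho_B]\le C$, Lemma 3.3 and the Cauchy–Schwarz inequality give

$$
\mathbb A[Z]\le C\ell_1^{-d/2}+C\big(L^{-d}\log^2N+L^2N^{-2}\big)^{1/2}.
$$

This proves (3.9).

Since $\ell_J=o(N)$, it follows that

$$
P_k\Psi(t,\cdot,y_1)\simeq\Psi(t,\cdot,y_1)\qquad\text{for bounded, uniformly continuous }\Psi(t,x,y). \tag{3.11}
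$$

By induction, $y_{k+1}\simeq v_k\simeq\xi_k\circ\dots\circ\xi_1(y_1)$ for $k<J$, and $v_J\simeq\xi_J(y_1)$. We may now use (3.11) to delete the operators $P_k$ in (3.10), one at a time from the right. The chain rule and (T3) identify the remaining product. ∎

**Lemma 3.5 (One-block estimate).** *For fixed $E\ge1$ and $|\alpha|\le m_*$,*

$$
F:=\mathbf 1\{y_1^0\le E\}\,\big|P_1[(\eta)_\alpha]-(u^N)^\alpha\big|\simeq0 .
$$

*Proof.* Let $B=\operatorname{supp}w_1$. Constants may depend on $E$ in this proof. If $y_1^0(0)\le E$, then $B$ contains at most $C\ell_1^{d+4}$ particles. Hence $F\le C\ell_1^{(d+4)m_*}$.

We claim that $\delta_N:=\sup\bar F\to0$. If $\rho_B>2E$, then (3.7) shows that $\{y_1^0\le E\}$ has conditional probability at most $2\exp(-c\ell_1^d)$. So $\bar F$ is uniformly small in this case.

Suppose $\rho_B\le2E$, and let $b\in\mathbb R^n$ be the mean of $\eta$ over $B$. The factorial moments of the multinomial law give, for distinct $x,x'\in B$,

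$$
\overline{(\eta(x))_\alpha}=b^\alpha+O(\ell_1^{-d}),\qquad\overline{(\eta(x))_\alpha(\eta(x'))_\alpha}=b^{2\alpha}+O(\ell_1^{-d}),\qquad\overline{(\eta(x))_\alpha^2}\le C .
$$

Thus $P_1[(\eta)_\alpha]-b^\alpha$ and $u^N-b$ have conditional second moments $O(\ell_1^{-d})$. On $\{y_1^0\le E\}$ we have $|(u^N)^\alpha-b^\alpha|\le C|u^N-b|$. The claim follows.

Using $\varphi^2\le2\bar\varphi^2+2(\varphi-\bar\varphi)^2$ and (3.6), and summing over translates, we obtain

$$
N^d\pi\big[\varphi^2(\langle F\rangle-2\delta_N)\big]\le C\ell_1^{(d+4)m_*+d+2}N^{-2}\mathcal D(\varphi)\le CN^{-1}\mathcal D(\varphi).
$$

The last step uses (2.1). By (3.4), $\mathbb A[F]\le2T\delta_N+C/N$. ∎

### 3.3 The cost of truncation

Let $\rho_k(x)$ be the mean of $|\eta|$ over the cube $B_k(x)$ with centre $x$ and radius $4\ell_k$. Define the event

$$
\mathcal B_k(x)=\Big\{\rho_k(x)\ge1\ \text{ and }\ \min_{|x'-x|\le1}y_k^0(x')\le\tfrac14\min\big(\rho_k(x),E_{k-1}\big)\Big\}.
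$$

On this event, the $k$-th copy is much smaller than the number of nearby particles suggests.

**Lemma 3.6 (Comparison of scales).**

*(i) There is a field $X_k\ge0$ with $\mathbb A[X_k]\le CN^{-2}$ such that, for all $e$,*

$$
|\nabla_ey_k|^2\le C\rho_k\big(X_k+\ell_k^{-d-2}\log^2N\big).
$$

*(ii) We have $\mathbb A[\rho_k\mathbf 1_{\mathcal B_k}]\le C\ell_k^2N^{-2}$.*

*(iii) For $k<J$ and $|z|_\infty\le\ell_{k+1}$,*

$$
\mathbb A\Big[\mathbf 1\big\{y_k^0\ge E_k/8,\ \ y_{k+1}^0(\cdot+z)\le E_k/64\big\}\Big]\le C(\ell_{k+1}/\ell_k)^{2d}\,\ell_{k+1}^2N^{-2}.
$$

*Proof.* (i) By (2.5), each component $Z$ of $\ell_k\nabla_ey_k(x)$ is regular on $B_k(x)$. The conditional law is invariant under permutations of the sites of $B_k(x)$. So $y_k(x)$ and $y_k(x+e)$ have the same conditional law, and $\bar Z=0$. Apply Lemma 3.3.

(ii) Fix $x$ and $x'$ with $|x'-x|\le1$. Regard $\rho=\rho_k(x)$ as a constant, and put

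$$
E=\min(\rho,E_{k-1}),\qquad Z=\big(P_k\cdots P_2\min(y_1^0,\rho)\big)(x').
$$

For $k=1$ the product of operators is empty. By (2.5), $Z$ is regular on $B_k(x)$.

Let $\rho\ge1$. For $2\le i\le k$, (T1) gives $\min(y_i^0,E)\ge P_i\min(y_{i-1}^0,E)$. Also $\min(s,E)\ge(E/\rho)\min(s,\rho)$ for $s\ge0$. Therefore $y_k^0(x')\ge EZ/\rho$. If $y_k^0(x')\le E/4$, it follows that $Z\le\rho/4$.

On the other hand, (3.8) gives $\bar Z\ge\rho-C(\rho\ell_1^{-d})^{1/2}\ge3\rho/4$. Thus $|Z-\bar Z|^2/\rho\ge\rho/4$ on the event in question. Apply Lemma 3.3 and sum over $x'$.

(iii) Suppose that the event occurs at $x$, and put $\rho=\rho_{k+1}(x+z)$. If $\rho>E_k/16$, then $\mathcal B_{k+1}(x+z)$ occurs, and (ii) applies.

Otherwise, consider $Z=(\ell_k/\ell_{k+1})^dy_k^0(x)$, which is regular on $B_{k+1}(x+z)$. By (2.4), $\overline{y_k^0(x)}\le\rho$. Hence

$$
y_k^0(x)-\overline{y_k^0(x)}\ge E_k/16\ge\max(\rho,1).
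$$

It follows that $|Z-\bar Z|^2/\rho\ge(\ell_k/\ell_{k+1})^{2d}\sim\ell_{k+1}^{-d/3}$. This is much larger than $\ell_{k+1}^{-d}\log^2N$, so Lemma 3.3 gives the bound. ∎

Take smooth functions $\psi:[0,T]\times\mathbb T^d\to\mathbb R^{n+1}$ and $h_j:[0,T]\times\mathbb T^d\to\mathbb R^d$, $j=1,\dots,n$. Our observable is

$$
G(t,\eta)=\langle\psi(t)\cdot v_J(\eta)\rangle .
$$

If $\eta'$ arises from $\eta$ by a jump of a particle of species $j$ from $z$ to $z+e$, set

$$
\omega(\eta,\eta')=N^d\big(G(\eta')-G(\eta)\big)-\frac1N\,e\cdot h_j\Big(\frac{z+e/2}N\Big). \tag{3.12}
$$

This function is bounded and antisymmetric. The fields $h_j$ will later approximate the random fields $D_j\Xi(u)\cdot\nabla\psi=\sum_{i=0}^nD_j\Xi^i(u)\nabla\psi^i$. The error of this approximation is measured by

$$
I(u;\psi,h)=\sum_j\int_{\mathbb T^d}u_j\,\big|D_j\Xi(u)\cdot\nabla\psi-h_j\big|^2\,dx .
$$

**Proposition 3.7 (Cost of truncation).** *There is a function $\mathcal W(\eta)\ge0$, independent of $\psi$ and $h$, such that*

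$$
\limsup_{N\to\infty}\mathbb E\int_0^T\mathcal W\,dt\le\frac C{K^2}\qquad\text{and}\qquad W_\omega\le C\,I(u^N;\psi,h)+\|\psi\|_\infty^2\mathcal W+\mathcal E,
$$

*where the remainder satisfies $\mathbb E\int_0^T|\mathcal E|\,dt\to0$.*

*Proof.* Put $g_{J+1}=\psi$ and $g_k=P_kM_kg_{k+1}$. Let $\epsilon_j$ be the $j$-th unit vector of $\mathbb R^n$. Since the $P_k$ are symmetric,

$$
N^d\frac{\partial G}{\partial\eta_j(z)}=\hat\epsilon_j\cdot g_1(z). \tag{3.13}
$$

By the mean value theorem, $N^d(G(\eta')-G(\eta))=\hat\epsilon_j\cdot\nabla_e\tilde g_1(z)$. Here the tilde refers to a configuration $\tilde\eta\ge0$ with $\sum_x|\tilde\eta-\eta|\le2$. The discrete product rule gives

$$
\nabla_e\tilde g_1=P_1\tilde M_1\cdots P_J\tilde M_J\nabla_e\psi+\sum_{k=1}^JP_1\tilde M_1\cdots P_{k-1}\tilde M_{k-1}P_k\big[(\nabla_e\tilde M_k)\,\tilde g_{k+1}(\cdot+e)\big]. \tag{3.14}
$$

*Step 1: The first term.* By (2.5), $\tilde M_k=M_k+o(1)$ uniformly. Also $N\nabla_e\psi=\partial_e\psi+o(1)$ uniformly. So the first term of (3.14), combined with the term containing $h_j$ in (3.12), contributes to $W_\omega$ at most

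$$
C\sum_{j,e}\langle\eta_j\Psi_{j,e}\rangle+o(1)\langle|\eta|\rangle,\qquad\Psi_{j,e}=\big|\hat\epsilon_j\cdot P_1M_1\cdots P_JM_J\partial_e\psi-e\cdot h_j\big|^2 .
$$

By (3.10) and (3.11),

$$
\Psi_{j,e}\simeq P_1\Psi'_{j,e},\qquad\Psi'_{j,e}=|D_j\Xi(u^N)\cdot\partial_e\psi-e\cdot h_j|^2 .
$$

These fields are bounded, and $\eta_j$ is uniformly integrable by (3.2). We may therefore replace $\langle\eta_j\Psi_{j,e}\rangle$ by $\langle\eta_jP_1\Psi'_{j,e}\rangle=\langle u_j^N\Psi'_{j,e}\rangle$. This gives the terms $CI+\mathcal E$.

*Step 2: Reduction of the sum to single scales.* Define

$$
\sigma_k=P_{k+1}\mathbf 1\{y_{k+1}^0\le E_k/64\}\quad(k<J),\qquad\sigma_J=1 .
$$

For large $N$, (2.5) gives $|\tilde y_i-y_i|\le1$ for all $i$. By (T1), (T2) and (2.3), it follows that

$$
|\tilde g_{k+1}|^2\le C\|\psi\|_\infty^2\sigma_k,\qquad|\tilde M_i|^2\le C\vartheta_i,\quad\text{where }\vartheta_i=\theta_i'(y_i^0/2).
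$$

Set

$$
b_k(x)=\max_e\ \sup_{\tilde\eta}\ |\nabla_e\tilde M_k(x)|^2\,\sigma_k(x+e),
$$

where the supremum runs over all $\tilde\eta\ge0$ with $\sum_x|\tilde\eta-\eta|\le2$. By Jensen's inequality, the square of the $k$-th summand in (3.14) is at most

$$
C\|\psi\|_\infty^2\,P_1\vartheta_1\cdots P_{k-1}\vartheta_{k-1}P_kb_k .
$$

This bound no longer depends on $\tilde\eta$.

In $W_\omega$, the bound is weighted by $CN^2|\eta|=CN^2v_0^0$. By (T1), $y_i^0\vartheta_i\le2v_i^0$. So for every field $F\ge0$,

$$
\langle v_{i-1}^0\,P_i(\vartheta_iF)\rangle=\langle y_i^0\vartheta_iF\rangle\le2\langle v_i^0F\rangle .
$$

Iterating, we see that the sum in (3.14) contributes at most $\|\psi\|_\infty^2\mathcal W$, where

$$
\mathcal W=CN^2\sum_{k=1}^J\langle y_k^0\,b_k\rangle .
$$

*Step 3: A pointwise bound.* We claim that

$$
\begin{aligned}
y_k^0b_k\le{}&C\big(K^{-2}+\ell_k^{-2}\big)\big(X_k+\ell_k^{-2}\rho_k\mathbf 1_{\mathcal B_k}\big)\\
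&+C\ell_k^{-d-2}\log^2N\ \mathbf 1\{y_k^0\ge E_k/8\}\sum_e\sigma_k(\cdot+e).
\end{aligned} \tag{3.15}
$$

Fix $x$, $e$ and $\tilde\eta$. Let $p_-\le p_+$ be the two numbers $y_k^0(x)$ and $y_k^0(x+e)$, and put $S=y_k^0(x)|\nabla_e\tilde M_k(x)|^2$. By (T1) and (2.3), $S=0$ unless

$$
p_+\ge E_k/2\qquad\text{and}\qquad p_-\le2\mathrm e^KE_k\le E_{k-1}/64 .
$$

Assume these inequalities. By (2.4), $p_+\le C\rho_k$, so $\rho_k\ge1$ because $K$ is large. The definition of $\mathcal B_k$ then shows that

$$
\rho_k\le4p_-\qquad\text{outside }\mathcal B_k. \tag{3.16}
$$

The sum of $v_{k-1}^0$ over the sites within distance $\ell_k$ of $x$ is at most $C\ell_k^d\rho_k$. Hence (2.2) and the Cauchy–Schwarz inequality yield

$$
|\nabla_ey_k|^2\le C\ell_k^{-2}\rho_k\,p_+,\qquad p_+\le2p_-+C\ell_k^{-4}\rho_k. \tag{3.17}
$$

*Case $p_+>4p_-$.* By (3.17), $p_+\le C\ell_k^{-4}\rho_k$. For large $N$ this excludes $\rho_k\le4p_-$, so $\mathcal B_k$ occurs. Thus

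$$
S\le Cp_+\le C\ell_k^{-4}\rho_k\mathbf 1_{\mathcal B_k}.
$$

*Case $p_+\le4p_-$.* Now $y_k^0(x)\ge E_k/8$. On the segment from $\tilde y_k(x)$ to $\tilde y_k(x+e)$, the zeroth component is at least $p_-/2$. By (T2) and (2.5),

$$
S\le\frac C{K^2}\Big(\frac{|\nabla_ey_k|^2}{p_-}+\ell_k^{-2d-2}\Big).
$$

On $\mathcal B_k$, the quotient is at most $C\ell_k^{-2}\rho_k$ by (3.17). Outside $\mathcal B_k$, it is at most $C(X_k+\ell_k^{-d-2}\log^2N)$ by (3.16) and Lemma 3.6(i).

Multiplying by $\sigma_k(x+e)\le1$ proves (3.15).

*Step 4: Conclusion.* Multiply (3.15) by $N^2$ and apply $\mathbb A$. By Lemma 3.6(i) and (ii), the first line gives at most $CK^{-2}+o(1)$.

For $k=J$, the second line gives at most

$$
CN^2\ell_J^{-d-2}\log^2N\le CN^{-1/2}\log^2N .
$$

For $k<J$, Lemma 3.6(iii) bounds it by

$$
C\ell_{k+1}^{2d+2}\ell_k^{-3d-2}\log^2N\le C\ell_k^{(2-3d)/5}\log^2N .
$$

Both bounds tend to zero for every $d\ge1$. ∎

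## 4 Convergence to renormalised solutions

### 4.1 Approximate equation and compactness

For $\psi$ and $h$ as above, put

$$
R(u;\psi,h)=\int_{\mathbb T^d}\Big[\partial_t\psi\cdot\Xi(u)+\psi\cdot D\Xi(u)f(u)+\sum_ja_ju_j\operatorname{div}h_j\Big]dx .
$$

**Lemma 4.1 (Approximate equation).** *With $\omega$ from (3.12),*

$$
G(t,\eta_t)-G(s,\eta_s)=\int_s^t\big(V_\omega+R(u^N;\psi,h)\big)\,dt'+o(1)
$$

*in $L^1(\mathbb P)$, uniformly in $0\le s\le t\le T$.*

*Proof.* Constants may depend on $K$, $\psi$ and $h$ in this proof. By Dynkin's formula, the left-hand side is the integral of $(\partial_t+\mathcal L)G$ plus a martingale increment.

In $\partial_tG$ we use $v_J\simeq\Xi(u^N)$. For the jumps, (3.12) and Taylor's formula give

$$
\mathcal L^{\rm diff}G=V_\omega+\sum_ja_j\langle u_j^N\operatorname{div}h_j\rangle+o(1)\langle|\eta|\rangle .
$$

Now consider a reaction $r$ at a site $z$. By (3.13), it changes $N^dG$ by $\hat\nu^r\cdot P_1(\tilde M_1\tilde g_2)(z)$, where $\tilde\eta\ge0$ and $\sum_x|\tilde\eta-\eta|\le|\nu^r|$. By (2.5), $\tilde M_1\tilde g_2=M_1g_2+o(1)$ uniformly. Both fields vanish where $y_1^0>E:=\mathrm e^KE_1+1$. Therefore

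$$
\mathcal L^{\rm react}G=\sum_r\kappa_r\Big\langle\mathbf 1\{y_1^0\le E\}\,P_1[(\eta)_{\alpha^r}]\,\big(\hat\nu^r\cdot M_1g_2+o(1)\big)\Big\rangle .
$$

Lemma 3.5 and (3.10) allow us to replace this by $\langle\psi\cdot D\Xi(u^N)f(u^N)\rangle$.

It remains to bound the expected quadratic variation of the martingale. The jumps contribute $N^{-d}\,\mathbb E\int W_\omega\,dt$, with $\omega$ formed from $h=0$. The reactions contribute at most

$$
CN^{-d}\sum_r\mathbb A\big[\mathbf 1\{y_1^0\le E\}P_1[(\eta)_{\alpha^r}]\big].
$$

Both are $O(N^{-d})$, by Proposition 3.7 and Lemma 3.5. Doob's inequality completes the proof. ∎

**Lemma 4.2 (Compactness).** *For $\phi\in C(\mathbb T^d)$,*

$$
\lim_{\tau\to0}\ \limsup_{N\to\infty}\ \sup_{\substack{s,t\le T\\|t-s|\le\tau}}\mathbb E\big|\langle\phi\,(\eta_t-\eta_s)\rangle\big|=0. \tag{4.1}
$$

*The laws of $u^N$ are tight in $L^1((0,T)\times\mathbb T^d)^n$. Every limit $u$ satisfies*

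$$
\mathbb E\operatorname*{ess\,sup}_{t<T}\int|u|\log(1+|u|)\,dx\le C. \tag{4.2}
$$

*Proof.* Take $\psi$ independent of time and $h=0$. Apply (3.5) to the two functions $\pm\mathbf 1_{[s,t]}\omega$. With Proposition 3.7, this gives

$$
\mathbb E\Big|\int_s^tV_\omega\,dt'\Big|\le C_\psi\big(K^{-1}+K|t-s|\big)+o(1).
$$

By Lemma 4.1 and (3.3),

$$
\mathbb E\big|\langle\psi\cdot(\hat\eta_t-\hat\eta_s)\rangle\big|\le C_\psi K^{-1}+C_{\psi,K}|t-s|+o(1),
$$

uniformly in $s$ and $t$. Letting $N\to\infty$, $\tau\to0$ and $K\to\infty$ proves (4.1) for smooth $\phi$. The general case follows by density.

Let $\Pi$ be the composition of a Fejér mean in space with averaging over a uniform partition of $(0,T)$. By (3.9) and (4.1), we can choose $\Pi$ so that

$$
\limsup_{N\to\infty}\mathbb E\|u^N-\Pi u^N\|_{L^1}
$$

is as small as we like. The variables $\Pi u^N$ are bounded in mean in a finite-dimensional space. This proves tightness.

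Finally, apply (3.2) to the uniform measures on finitely many intervals with rational endpoints. By convexity, the bound also holds for $u^N$. By lower semicontinuity, it holds for $u$ with right-hand side $C$. Exhausting all such intervals gives (4.2). ∎

### 4.2 Renormalised formulation

Fix a subsequence along which $u^N\to u$ in law. Neither $u^N$ nor $u$ depends on $K$.

**Lemma 4.3 (Limit equation with a small defect).** *Almost surely, $\sqrt{u_j}\in L^2(0,T;H^1(\mathbb T^d))$ for all $j$. For every large $K$, there is a random variable $\delta_K\ge0$ with $\mathbb E\,\delta_K\le C/K$ such that, almost surely,*

$$
\begin{aligned}
\Big|\int\psi(0)\cdot\Xi(u_0)+\iint\Big[&\partial_t\psi\cdot\Xi(u)+\psi\cdot D\Xi(u)f(u)\\
&-\sum_ja_j\nabla u_j\cdot\big(D_j\Xi(u)\cdot\nabla\psi\big)\Big]\Big|\le\delta_K\|\psi\|_\infty
\end{aligned} \tag{4.3}
$$

*for all $\psi\in C_c^\infty([0,T)\times\mathbb T^d)^{n+1}$.*

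*Proof.* Let $\|\psi\|_\infty\le1$. By (H3) and (3.2),

$$
\Big|G(0,\eta_0)-\int\psi(0)\cdot\Xi(u_0)\Big|\le\big\langle|v_J(\eta_0)-P_J\cdots P_1\hat\eta_0|\big\rangle+\|\Xi(u_0)-\hat u_0\|_{L^1}+o(1),
$$

with $o(1)$ in $L^1(\mathbb P)$. The first two terms on the right do not depend on $\psi$. Their expectation is at most $C/K$, by (3.3) and (H3).

Let $C_1$ be the constant in front of $I$ in Proposition 3.7, and define

$$
\Lambda(u;\psi,h)=-\int\psi(0)\cdot\Xi(u_0)-\int_0^T\big(R(u;\psi,h)+C_1K\,I(u;\psi,h)\big)\,dt .
$$

Take finitely many pairs $(\psi^{(i)},h^{(i)})$ with $\|\psi^{(i)}\|_\infty\le1$. Apply Lemma 4.1 on $[0,T]$ to each of them, noting that $G(T,\cdot)=0$. Then (3.5) and Proposition 3.7 give

$$
\limsup_{N\to\infty}\mathbb E\max_i\Lambda(u^N;\psi^{(i)},h^{(i)})\le\frac{H_0}K+\frac K2\cdot\frac C{K^2}+\frac CK. \tag{4.4}
$$

The functions $\Xi$, $D\Xi$ and $D\Xi\,f$ are bounded and continuous. So each $\Lambda(\cdot\,;\psi,h)$ is continuous on the non-negative functions in $L^1$ and grows at most linearly. The norms $\|u^N\|_{L^1}$ are uniformly integrable by (3.2). Hence (4.4) holds with $u$ in place of $u^N$.

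Let the finite family increase to a countable family that contains $(0,0)$ and is dense in the $C^1$-norm. By monotone convergence,

$$
\delta_K:=\sup_{\|\psi\|_\infty\le1,\ h}\Lambda(u;\psi,h)\ge0\qquad\text{satisfies}\qquad\mathbb E\,\delta_K\le C/K .
$$

Fix a realisation with $\delta_K<\infty$. Taking $\psi=0$ shows that

$$
a_j\Big|\iint u_j\operatorname{div}h_j\Big|\le\delta_K+C_1K\iint u_j|h_j|^2\qquad\text{for all smooth }h_j .
$$

By the Riesz representation theorem, $\nabla u_j=u_j\mathsf w_j$ with $\mathsf w_j\in L^2(u_j\,dx\,dt)$. Thus $\nabla\sqrt{u_j}\in L^2$.

For general $\psi$, choose smooth $h_j$ converging to $D_j\Xi(u)\cdot\nabla\psi$ in $L^2(u_j\,dx\,dt)$. Then $\int I\,dt\to0$, and $\iint u_j\operatorname{div}h_j=-\iint\nabla u_j\cdot h_j$ converges. Applying this to $\pm\psi$ proves (4.3). ∎

We remove the defect with Fischer's weak chain rule [Fi15, Lemma 4]. Its localised version [HT26, Lemma 4.5] gives the following statement on the torus, by a partition of unity.

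**Lemma 4.4 (Weak chain rule).** *Let $v\in L^2(0,T;H^1(\mathbb T^d))^m$, $v_{\rm in}\in L^1$, $p\in L^1$ and $\mathsf z\in L^2$. Suppose that*

$$
\Big|\int\psi(0)\cdot v_{\rm in}+\iint\big[\partial_t\psi\cdot v+\psi\cdot p-\mathsf z:\nabla\psi\big]\Big|\le\delta\|\psi\|_\infty
$$

*for all $\psi\in C_c^\infty([0,T)\times\mathbb T^d)^m$. Let $\Theta\in C^\infty(\mathbb R^m)$ have compactly supported derivative. Then, for all $\phi\in C_c^\infty([0,T)\times\mathbb T^d)$,*

$$
\Big|\int\phi(0)\Theta(v_{\rm in})+\iint\big[\partial_t\phi\,\Theta(v)+\phi\,D\Theta(v)p-\mathsf z:\nabla(\phi D\Theta(v))\big]\Big|\le C\delta\|\phi\|_\infty\|D\Theta\|_\infty .
$$

*Proof of Theorem 2.2.* Lemma 4.2, applied for all $T\in\mathbb N$, gives tightness of $u^N$. The empirical measures have the same limits as $u^N\,dx\,dt$, because $\ell_1=o(N)$. The regularity required in Definition 2.1 follows from (4.2) and Lemma 4.3. By Fatou's lemma, $\liminf_{K\to\infty}\delta_K=0$ almost surely. Fix a realisation with these properties.

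Let $\zeta$ be as in Definition 2.1. It equals a constant $\zeta_\infty$ for $|u|\ge R_0$, say. On $\mathcal C$, define

$$
\Theta(y)=\zeta_\infty+\chi(y^0-R_0)\big(\zeta(y^1,\dots,y^n)-\zeta_\infty\big),
$$

and extend it smoothly to $\mathbb R^{n+1}$ with compactly supported derivative. This function does not depend on $K$.

Suppose that $E_J>R_0+1$. If $|u|<E_J$, then $\Xi(u)=\hat u$. If $|u|\ge E_J$, then $\Xi^0(u)\ge E_J$. Hence $\Theta\circ\Xi=\zeta$. Moreover, $D\Theta(\Xi(u))$ vanishes for $|u|\ge R_0+1$, and $D\Xi$ is constant on $\{|u|<E_J\}$.

Apply Lemma 4.4 to (4.3), with

$$
v=\Xi(u),\qquad v_{\rm in}=\Xi(u_0),\qquad p=D\Xi(u)f(u),\qquad\mathsf z=\sum_ja_jD_j\Xi(u)\otimes\nabla u_j .
$$

These functions have the required integrability, since $D\Xi$ has compact support and $\nabla\sqrt{u_j}\in L^2$. By the preceding paragraph, the resulting expression is exactly the left-hand side of (2.6). Its modulus is therefore at most $C\delta_K\|\phi\|_\infty\|D\Theta\|_\infty$ for all large $K$. It does not depend on $K$, so it vanishes. Since $T$ was arbitrary, $u$ is a global renormalised solution. ∎

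*Proof of Theorem 2.3.* By Theorem 2.2 and weak–strong uniqueness (Appendix A.1), every limit point coincides with $U$ on $(0,T^*)$. Thus $u^N\to U$ in $L^1((0,T)\times\mathbb T^d)^n$ in probability. By (3.2), the convergence also holds in mean, so

$$
\int_0^T\mathbb E\Big|\langle\phi\,\eta_t\rangle-\int\phi\,U(t)\Big|\,dt\to0 .
$$

By (4.1) and the continuity of $U$, the integrands are asymptotically equicontinuous on $[0,T]$. They therefore converge to zero uniformly. ∎

## A Appendix

### A.1 Weak–strong uniqueness on the torus

We use the following case of the main theorem of [Fi17]. Let $\Omega$ be a bounded Lipschitz domain, and let the matrices $A_j(x)$ be bounded and uniformly elliptic. Let $f$ be locally Lipschitz, with $f_j\ge0$ on $\{u_j=0\}$ and $\sum_jf_j(u)\log(u_j/u_j^*)\le0$. Consider

$$
\partial_tu_j=\operatorname{div}(A_j\nabla u_j)+f_j(u)
$$

with no-flux boundary conditions. Then every renormalised solution coincides with a strong solution having the same initial value, for as long as the latter exists.

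Our reaction terms satisfy these assumptions by (1.3). The periodic problem reduces to this setting as follows. Embed $\mathbb T^d$ as a smooth hypersurface of $\mathbb R^{d+1}$, and take normal coordinates $(x,s')$ with Jacobian $\mathcal J(x,s')>0$. Replace $s'$ by $s=\int_0^{s'}\mathcal J(x,\tau)\,d\tau$. For small $s_0$, this gives a measure-preserving diffeomorphism $\Phi$ from $\mathbb T^d\times[0,s_0]$ onto the closure of a smooth bounded domain $\Omega$.

Extend a periodic solution constantly in $s$ and transport it by $\Phi$. Renormalised and strong solutions of (1.1) then become solutions of the same kind for the no-flux problem in $\Omega$, with

$$
A_j=a_j\,(D\Phi\,D\Phi^\top)\circ\Phi^{-1}.
$$

Hence they coincide.
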